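\documentclass[12pt]{amsart}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Monotone counterexamples to Lagrangian recurrence]{Monotone and simply connected counterexamples to Lagrangian Poincar\'e recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Lagrangian Poincar\'e recurrence fails for monotone Lagrangian tori and autonomous Hamiltonians in all dimensions $4$ and greater. It also fails for simply connected Lagrangians, and for autonomous Hamiltonians on every symplectic manifold of dimension at least $8$.
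\end{abstract}

\maketitle

\section{Introduction}

The Lagrangian Poincar\'e recurrence conjecture (LPR) of Ginzburg and Viterbo predicts that a closed Lagrangian submanifold $L$ of a symplectic manifold $(M,\om)$ meets $\varphi^k(L)$ for infinitely many $k\geq 1$, whenever $\varphi$ is a compactly supported Hamiltonian diffeomorphism; see \cite{GG19}. It holds on surfaces, for pseudo-rotations of $\C P^n$ \cite{GG18}, and for certain tori in $S^2\times S^2$ \cite{PS}. In general it is false. Bro\'ci\'c and Shelukhin \cite{BS} found counterexamples in every symplectic manifold of dimension at least $6$, and Schmitz \cite{Sch24, Sch25} found counterexamples in most closed toric $4$-manifolds.

These counterexamples share two features. The Lagrangian is irrational, meaning that the group $\om(\pi_2(M,L))\subset\R$ is not discrete. Moreover, its iterates accumulate on a smooth Lagrangian, and they avoid each other because they differ by small non-exact deformations. In view of the first feature, it was suggested in \cite{BS} that LPR may still hold for rational Lagrangians. We disprove this in every dimension greater than two, and we show that the second feature is not needed either.

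Recall that $L$ is \emph{monotone} if on $\pi_2(M,L)$ the symplectic area is a positive multiple of the Maslov index. Monotone Lagrangians are rational. Let $\phi^t_H$ be the flow of an autonomous Hamiltonian $H\colon M\to\R$, and let $\tau>0$. We call $L$ \emph{$\tau$-wandering} for $H$ if
\[
\phi_H^t(L)\cap L=\emptyset \quad\text{for all real $t$ with } |t|\geq\tau.
\]
In this case LPR fails for $L$ and $\varphi=\phi^t_H$, for each $t\geq\tau$.

\begin{thm}\label{thm: monotone}
For every $n\geq 2$ there exist a closed symplectic manifold $(M,\om)$ of dimension $2n$ and $H\in C^\infty(M)$ such that, for every $\tau>0$, some monotone Lagrangian torus in $M$ is $\tau$-wandering for $H$. More precisely:
\begin{enumerate}
\item[(i)] one can take $M=\R^{2n}/\Z^{2n}$ with any constant symplectic form which is not a real multiple of a rational form;
\item[(ii)] for $n\geq 3$ one can also choose $(M,\om)$ so that $[\om]$ is integral.
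\end{enumerate}
\end{thm}

For instance, (i) applies to a product of two $2$-tori with irrational ratio of areas. The Lagrangians in the next result have no non-exact deformations at all.

\begin{thm}\label{thm: rigid}
For every even $n\geq 6$ and each of the following two properties, there exist a closed symplectic manifold $M$ of dimension $2n$, a function $H\in C^\infty(M)$, and a closed $1$-wandering Lagrangian $L\subset M$ with that property:
\begin{enumerate}
\item[(i)] $L$ is diffeomorphic to $S^3\times S^{n-3}$, and hence simply connected;
\item[(ii)] $L$ is monotone and $H^1(L;\R)=0$.
\end{enumerate}
\end{thm}

Finally, from dimension $8$ on, the theorem of \cite{BS} can be strengthened with no assumption on $M$.

\begin{thm}\label{thm: every}
Every symplectic manifold $M$ of dimension at least $8$ carries a function $H\in C^\infty_c(M)$ such that, for every $\tau>0$, some Lagrangian torus in $M$ is $\tau$-wandering for $H$. In particular, LPR fails for autonomous Hamiltonian diffeomorphisms of $M$ arbitrarily $C^\infty$-close to the identity.
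\end{thm}

These results leave one natural version of LPR open. In all our examples the larger group $\om(H_2(M,L;\Z))$ is not discrete. We were unable to prove or disprove LPR when this group is discrete. That case includes monotone Lagrangians in $\R^{2n}$, and Lagrangians on which a prequantum line bundle over $M$ has trivial holonomy. We also do not know whether LPR fails in $\R^4$, or whether Theorem \ref{thm: every} holds in dimension $6$.

Our constructions use several earlier ideas. The flows in Theorem \ref{thm: monotone}(i) are the linear flows on irrational tori studied by Zehnder \cite{Zeh} and Herman \cite{Her}. Sweeping an isotropic submanifold around a loop in the time--energy plane of a flow goes back to Mohnke \cite{Moh}. Theorem \ref{thm: every} suspends the contraction used in \cite{BS}, which rests on work of Chekanov \cite{Chek}. The closest precedent for Theorem \ref{thm: rigid} is due to Keating, Smith and Wemyss \cite[Proposition 6.11]{KSW}, who used irrational fluxes in a torus fibration to obtain infinitely many disjoint Lagrangian $3$-spheres in a compact $6$-manifold. The $6$-manifold in our proof of part (i) is a variant of theirs, and our spheres are disjoint for the same reason. We need in addition that the spheres form one orbit of a symplectomorphism and, for part (ii), an aspherical version of the construction.

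The proofs start from a symplectomorphism $\psi$, not required to be Hamiltonian, whose iterates displace a Lagrangian $K$. On the product of its mapping torus with a circle, $\psi$ becomes the return map of a Hamiltonian flow. The product of $K$ with a small displaceable Lagrangian wanders under this flow. It is monotone if the small factor is monotone and $\pi_2$ does not detect the irrational periods that displace $K$. For Theorem \ref{thm: rigid}, we take $K$ to be $T^2\times[0,1]$ with both ends closed off, so that each end kills one class in $H_1(T^2;\R)$. At each end $\psi$ displaces $K$ by an irrational flux along the surviving class, and a twist interpolates between the two ends.

\begin{rmk}
The Lagrangians $\phi_H^{k\tau}(L)$, $k\in\Z$, are pairwise disjoint and Hamiltonian isotopic. Thus monotone Lagrangians, and simply connected ones, can have infinite packing number in a closed symplectic manifold. In Theorem \ref{thm: rigid} the orbit has no subsequence that $C^1$-converges to an embedded Lagrangian. Otherwise two of its members would be graphs of closed, hence exact, $1$-forms over the limit, and they would intersect.
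\end{rmk}

\section{Proofs of the main results}

We write $z_j=p_j+iq_j$ for the coordinates on $\C^d$, with symplectic form $\sum dp_j\wedge dq_j$, and we use the convention $\iota_{X_H}\om=-dH$. Thus $p_1$ generates translation in $q_1$. The torus
\[
S_\eps=\{|z_1|=\dots=|z_d|=\eps\}\subset\C^d
\]
is monotone. Fix an irrational number $\theta$, and a smooth function $f\colon\R/\Z\to\R$ with $f(s)=s$ for $|s|\leq 1/4$. Let $F=\R^4/\Z^4$, with coordinates $(a_1,b_1,a_2,b_2)$ and form $\om_F=da_1\wedge db_1+da_2\wedge db_2$.

We begin with the suspension construction. Let $\psi$ be a symplectomorphism of a closed symplectic manifold $X$. Let $d\geq1$, and let $N$ be a closed symplectic manifold, possibly a point. The group $\Z^d\times\Z^d$ acts freely, properly and symplectically on $X\times\C^d\times N$ by
\begin{equation}\label{eq: action}
(j,k)\cdot(x,p,q,u)=(\psi^{-k_1}(x),\,p+j,\,q+k,\,u).
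\end{equation}
The quotient $M$ is a closed symplectic manifold, and $H=f(p_1)$ is a function on it.

\begin{lem}\label{lem: suspension}
Let $K\subset X$ be a closed connected Lagrangian with $\psi^k(K)\cap K=\emptyset$ for all $k\neq0$. Let $S\subset\{|z|<\delta\}\times N$ be a closed connected Lagrangian, where $0<\delta\leq1/4$. Then $K\times S$ projects diffeomorphically onto a Lagrangian $L\subset M$ which is $2\delta$-wandering for $H$. If $\pi_2(X,K)=0$ and $S$ is monotone in $\C^d\times N$, then $L$ is monotone.
\end{lem}

\begin{proof}
The ball $\{|z|<\delta\}$ is disjoint from its non-trivial lattice translates, so $L$ is embedded. On $\{|p_1|<1/4\}$ the map $\phi_H^t$ adds $t$ to $q_1$. Suppose that $\phi_H^t(L)$ meets $L$. Then there are points $(x,p,q,u)$ and $(x',p',q',u')$ of $K\times S$ and an integer $k_1$ with
\[
x'=\psi^{-k_1}(x),\qquad q_1'=q_1+t+k_1.
\]
The first equation forces $k_1=0$, and the second then gives $|t|<2\delta$.

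Every disk in $M$ with boundary on $L$ lifts to a disk in $X\times\C^d\times N$ with boundary on $K\times S$. Its area and its Maslov index are the sums of those of its projections to $X$ and to $\C^d\times N$. If $\pi_2(X,K)=0$, the first projection contributes nothing. This proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: monotone}]
(i) We first find a primitive vector $w\in\Z^{2n}$ such that the hyperplane $\Pi=\ker\om(w,\cdot)$ is not spanned by lattice vectors. Suppose there is none. Then $\om(w,\cdot)$ is a real multiple of a rational covector for every $w\in\Z^{2n}$. For the standard basis, write $\om(e_i,\cdot)=c_i\eta_i$, where $c_i\neq0$ and the $\eta_i$ form a basis of $(\Q^{2n})^*$. Taking $w=e_1+e_i$ shows that $c_i/c_1\in\Q$. So $\om/c_1$ is rational, contrary to the assumption.

Let $\Pi_0\subsetneq\Pi$ be the real span of $\Pi\cap\Z^{2n}$, and note that $w\in\Pi_0$. The map $v\mapsto-\om(v,\cdot)$ identifies $\Pi$ with the annihilator of $w$, which is spanned by integral covectors. Hence there is $v\in\Pi\setminus\Pi_0$ such that $\eta=-\om(v,\cdot)$ is integral. It induces a map $\eta\colon M\to\R/\Z$, and we set $H=f\circ\eta$. The flow of $H$ preserves $\eta$, and on $\{|\eta|<1/4\}$ it is translation by $tv$. Choose a linear function $\ell$ on $\R^{2n}$ with $\ell|_{\Pi_0}=0$ and $\ell(v)=1$.

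Let $P$ be a complement of $\R w$ in $\Pi$. It is a symplectic subspace, which we identify with $\C^{n-1}$. Given $\tau>0$, let $L\subset M$ be the image of $\R w+S_\eps$, where $S_\eps\subset P$. The map $(s,y)\mapsto sw+y$ from $\R/\Z\times P$ to $M$ is an immersion. Since $w$ is primitive, it is an embedding near $\R/\Z\times\{0\}$. So for small $\eps$ the set $L$ is an embedded Lagrangian torus. We also take $\eps$ so small that $|\eta|<1/4$ and $|\ell|<\tau/2$ on $S_\eps$. As $\eta(w)=0$, we have $\phi^t_H(L)=L+tv$.

If $L+tv$ meets $L$, then
\[
y+tv+sw-y'\in\Z^{2n}\quad\text{for some } y,y'\in S_\eps,\ s\in\R.
\]
This vector lies in $\Pi$, hence in $\Pi_0$. Applying $\ell$ gives $t=\ell(y')-\ell(y)$, so $|t|<\tau$. Thus $L$ is $\tau$-wandering.

Every disk with boundary on $L$ lifts to the universal cover $\R^{2n}=P^\om\times P$, with boundary on $\R w\times S_\eps$. Here $\R w$ is a line in the symplectic plane $P^\om$. The area and Maslov index of the disk therefore equal those of its projection to $P$, and $L$ is monotone.

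(ii) Take $X=F$ and
\[
\psi(a_1,b_1,a_2,b_2)=(a_1,\,b_1-b_2,\,a_2+a_1,\,b_2),\qquad K=\{a_1=\theta,\ a_2=0\}.
\]
The map $\psi$ is symplectic, and the tori $\psi^k(K)=\{a_1=\theta,\ a_2=k\theta\}$ are pairwise disjoint. Also $\pi_2(X,K)=0$. Lemma \ref{lem: suspension}, with $d=n-2$, $N$ a point and $S=S_\eps$ for small $\eps$, gives the required tori.

It remains to check that $[\om]$ is integral. The form $\om$ is the sum of two pull-backs: that of the standard form on $\R^{2d}/\Z^{2d}$, and that of the closed form induced by $\om_F$ on the mapping torus $X_\psi$. The first is integral. For the second, consider the Wang sequence with integer coefficients,
\[
H_2(X)\to H_2(X_\psi)\to\ker\big(\psi_*-\id\colon H_1(X)\to H_1(X)\big)\to0.
\]
Each class in the kernel is represented by a straight loop through the origin, which $\psi$ fixes pointwise. Such a loop sweeps out a torus of area zero in $X_\psi$. These tori and the image of $H_2(X)$ generate $H_2(X_\psi)$, so all periods are integers.
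\end{proof}

Theorem \ref{thm: rigid} will follow from Lemma \ref{lem: suspension} and the next statement.

\begin{prop}\label{prop: six}
For each of the following two properties, there exist a closed symplectic $6$-manifold $X$, a symplectomorphism $\psi$ of $X$, and a closed connected Lagrangian $K\subset X$ with that property, such that $\psi^k(K)\cap K=\emptyset$ for all $k\neq0$:
\begin{enumerate}
\item[(i)] $K$ is diffeomorphic to $S^3$;
\item[(ii)] $\pi_2(X,K)=0$ and $H^1(K;\R)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $C=\{a_1=a_2=0\}\subset F$, and let $R_i^s\colon F\to F$ add $s$ to the coordinate $a_i$. Let $D_r\subset\C$ be the open disk of radius $r$, with coordinate $z=x+iy$ and form $dx\wedge dy$. By a \emph{cap} we mean the following data:
\begin{itemize}
\item a closed symplectic $6$-manifold $W$ containing $D_r\times F$ as an open symplectic submanifold, for some $0<r\leq1/8$;
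\item a compact Lagrangian $V\subset W$ with $\partial V=\{0\}\times C$ and $V\cap(D_r\times F)=[0,r)\times C$;
\item a symplectic action $\rho^s$ of $\R/\Z$ on $W$ which equals $\id\times R_2^s$ on $D_r\times F$, such that $\rho^s(V)\cap V=\emptyset$ for all $s\neq0$.
\end{itemize}
We first construct $(X,\psi,K)$ from an arbitrary cap, and then give one cap for each of (i) and (ii).

\smallskip
\emph{Step 1: the middle piece.} Let $X_0$ be the quotient of $\R/\Z\times\R\times F$, with the form $dx\wedge dy+\om_F$, by the relation
\[
(x,y+1,u)\sim(x,y,R_1^\theta R_2^\theta u).
\]
Choose a smooth function $g\colon\R/\Z\to\R$ with $g=0$ for $|x|\leq1/8$ and $g=1$ for $|x-1/2|\leq1/8$. The formula
\[
\psi_0(x,y,u)=(x,\,y+g(x),\,R_2^{-\theta}u)
\]
defines a symplectomorphism of $X_0$. Let $K_0=[0,1/2]\times\{0\}\times C$, a Lagrangian with boundary. The function $a_1-a_2\colon X_0\to\R/\Z$ is well defined and vanishes on $K_0$, and $\psi_0$ increases it by $\theta$. Hence $\psi_0^k(K_0)\cap K_0=\emptyset$ for $k\neq0$.

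The coordinates $z=x+iy$ and $z=1/2-x-iy$ give two disjoint symplectic copies of $D_r\times F$ in $X_0$. The Lagrangian $K_0$ meets each of them in $[0,r)\times C$. On the first copy $\psi_0=\id\times R_2^{-\theta}$. On the second copy $\psi_0=\id\times R_1^{\theta}$, because
\[
(x,y+1,R_2^{-\theta}u)\sim(x,y,R_1^\theta u).
\]

\smallskip
\emph{Step 2: gluing.} Let $(W,V,\rho)$ be a cap. Let $(W',V',\rho')$ be a second copy of it in which the indices $1$ and $2$ on $F$ are exchanged, so that $\rho'^s=\id\times R_1^s$ on $D_r\times F$. We form the symplectic sum \cite{Gom} explicitly. The map
\[
\jmath(z)=\sqrt{r^2-|z|^2}\;\bar z/|z|
\]
is a symplectomorphism of $D_r\setminus\{0\}$ which preserves the interval $(0,r)$. Delete the central fiber $\{0\}\times F$ from each of the four copies of $D_r\times F$ in $X_0\sqcup W\sqcup W'$. Using $\jmath\times\id$, glue the first punctured copy in $X_0$ to the one in $W$, and the second to the one in $W'$. The result is a closed symplectic manifold $X$. The interiors of $K_0$, $V$ and $V'$ fit together into a closed Lagrangian $K$, diffeomorphic to $V\cup_C V'$.

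Since $\jmath\times\id$ commutes with $\id\times R_i^s$, the maps $\psi_0$, $\rho^{-\theta}$ and $\rho'^{\theta}$ glue to a symplectomorphism $\psi$ of $X$. The three glued pieces are $\psi$-invariant open sets covering $X$, and $K$ meets them exactly in the interiors of $K_0$, $V$ and $V'$. In each piece, $\psi^k(K)$ misses $K$ for $k\neq0$: in the first by Step 1, and in the other two because $k\theta\notin\Z$.

\smallskip
\emph{Step 3: the cap for (i).} Let $\pi\colon E\to\C P^1$ be the Lefschetz fibration obtained by blowing up the base points of a generic pencil of plane cubics. Give $E$ a K\"ahler form $\om_E$ for which the fibers have area $1$. We may assume that $T=\pi^{-1}(0)$ is a regular fiber. Choose an embedded vanishing path which leaves $0$ along the positive real axis. Its thimble is an embedded Lagrangian disk $\Delta\subset E$ that meets $T$ exactly in its boundary $c$; see \cite[Section 16]{Sei}. The curve $c$ does not separate $T$, since the singular fibers are irreducible. By Moser's argument we can therefore identify $T$ with $(\R^2/\Z^2,da_1\wedge db_1)$ so that $c=\{a_1=0\}$.

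Symplectic parallel transport along rays identifies a neighborhood of $T$ smoothly with $D_r\times T$, and the part of $\Delta$ in it with $[0,r)\times c$. At points of $\{0\}\times T$ we have $\om_E=h\,dx\wedge dy+da_1\wedge db_1$ for a positive function $h$ on $T$. Replacing the coordinate $z$ by $\sqrt h\,z$ and decreasing $r$, we may assume that $h=1$. Then $\om_E$ agrees with the product form $\om_0$ at these points.

The homotopy formula for the contraction $(z,u)\mapsto(sz,u)$ gives a primitive $\beta$ of $\om_E-\om_0$ which vanishes at the points of $\{0\}\times T$. The set $[0,r)\times c$ is preserved by the contraction and is Lagrangian for both forms, so $\beta$ pulls back to zero on it. Hence the Moser vector field defined by $\beta$ vanishes on $\{0\}\times T$ and is tangent to $[0,r)\times c$. After decreasing $r$ again, its flow gives a symplectic embedding $D_r\times T\subset E$ for which $\Delta\cap(D_r\times T)=[0,r)\times c$.

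Now let $W=E\times\R^2/\Z^2$, with coordinates $(a_2,b_2)$ on the second factor. Let $V=\Delta\times\{a_2=0\}$, and let $\rho^s$ add $s$ to $a_2$. This is a cap. Both $V$ and $V'$ are solid tori, and their meridians are the $b_1$-circle and the $b_2$-circle of $C$ respectively. So $K\cong S^3$.

\smallskip
\emph{Step 4: the cap for (ii).} Let $\widetilde W=\C/(\Z+i\Z)\times F$, and consider the free symplectic involution
\[
\sigma(\zeta,a_1,b_1,a_2,b_2)=(-\zeta,\,-a_1,\,-b_1,\,a_2,\,b_2+\tfrac12).
\]
Set
\[
W=\widetilde W/\sigma,\qquad V=\big([-\tfrac14,\tfrac14]\times C\big)/\sigma,
\]
and embed $D_r\times F$ in $W$ by $\zeta=1/4-z$. Let $\rho^s$ add $s$ to $a_2$. The function $a_2\colon W\to\R/\Z$ is well defined and vanishes on $V$, so this is a cap.

The manifold $V$ deformation retracts onto the Klein bottle $(\{0\}\times C)/\sigma$. Hence the restriction $H^1(V;\R)\to H^1(C;\R)$ is injective, with image $\R\,db_2$. For $V'$ the image is $\R\,db_1$. The Mayer--Vietoris sequence gives $H^1(K;\R)=0$.

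The double cover $\widetilde W\to W$ is trivial over $D_r\times F$, and the same holds for $W'$. Gluing these two covers to the trivial double cover of $X_0$ gives a double cover $\widetilde X\to X$. The manifold $\widetilde X$ is an $F$-bundle over a closed oriented surface $\Sigma$, made of four twice-punctured tori joined in a cycle by four necks. The preimage $\widetilde K$ of $K$ is a sub-bundle with fiber $C$, lying over a closed curve $\gamma\subset\Sigma$ that crosses each neck once. Thus $\gamma$ is non-zero in $H_1(\Sigma;\Z)$, and it has infinite order in $\pi_1(\Sigma)$. The manifolds $F$ and $\Sigma$ are aspherical, and $\pi_1(C)\to\pi_1(F)$ is injective. The homotopy sequences of the two bundles now show that $\pi_2(\widetilde X)=0$ and that $\pi_1(\widetilde K)\to\pi_1(\widetilde X)$ is injective. Therefore $\pi_2(X,K)\cong\pi_2(\widetilde X,\widetilde K)=0$.
\end{proof}

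\begin{proof}[Proof of Theorem \ref{thm: rigid}]
Write $n=2m+4$ with $m\geq1$. We use Polterovich's Lagrangian sphere (see \cite{ALP})
\[
S=\{(z,[\bar z]) : |z|=1/8\}\subset\C^{m+1}\times\C P^m.
\]
Here the Fubini--Study form is scaled so that its pull-back by the Hopf map equals the restriction of the standard form to $\{|z|=1/8\}$. Complex conjugation reverses its sign, so $S$ is Lagrangian. Since $S\cong S^{2m+1}$ is $2$-connected, the group $\pi_2(\C^{m+1}\times\C P^m,S)$ is generated by a line in $\C P^m$. This line has positive area and Maslov index $2m+2$, so $S$ is monotone.

Apply Lemma \ref{lem: suspension} to $(X,\psi,K)$ from Proposition \ref{prop: six}, with $d=m+1$, $N=\C P^m$ and $\delta=1/4$. We obtain a closed manifold of dimension $4m+8=2n$ and a $1$-wandering Lagrangian $L\cong K\times S^{n-3}$. In case (i), $L\cong S^3\times S^{n-3}$. In case (ii), $L$ is monotone by the lemma, and $H^1(L;\R)=H^1(K;\R)=0$.
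\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: every}]
Let $\dim M=2n\geq8$ and $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Let $Q$ be the mapping torus of $A\colon T^2\to T^2$. The cotangent lift of $A$ to $T^*T^2=T^2\times\R^2$ is $\psi(b,a)=(Ab,A^{-1}a)$. Thus
\[
T^*Q\times\C^{n-3}=(T^*T^2\times\C^{n-2})/\Z,
\]
where $k\in\Z$ acts by $\psi^{-k}$ on $T^*T^2$ and adds $k$ to $q_1$, as in \eqref{eq: action}.

We claim that a neighborhood $U$ of $Q\times\{0\}$ in this manifold embeds symplectically into $M$. The argument is standard; compare \cite{ALP}. By the Gromov--Lees theorem \cite{Lees}, a closed $3$-manifold with trivial complexified tangent bundle admits a Lagrangian immersion into $\C^3$. This applies to $Q$, which is orientable and hence parallelizable. Let $\iota\colon Q\to\C^3$ be a generic such immersion, so that its self-intersections are finitely many double points. Choose $h\colon Q\to\R$ taking different values at the two preimages of each double point. The maps
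\[
(\iota,sh,0,\dots,0)\colon Q\to\C^3\times\C^{n-3},\qquad s\in[0,1],
\]
are isotropic immersions. The one with $s=1$ is an embedding. Its symplectic normal bundle is trivial, because this is so for $s=0$. After rescaling, the embedding lies in a Darboux chart of $M$. By Weinstein's theorem \cite{Wei}, a neighborhood of a closed isotropic submanifold is determined by its symplectic normal bundle. The claim follows, and we regard $U$ as a subset of $M$.

For small $0<\delta\leq1/4$, the image $Y$ of the compact set
\[
\{|a|\leq\delta,\quad |p_1|\leq\delta,\quad |q_1|\leq2,\quad |z_j|\leq\delta\ \text{for } j\geq2\}
\]
is contained in $U$. Choose $H\in C_c^\infty(U)$ equal to $p_1$ near $Y$, and extend it by zero to $M$. Let $e$ be an eigenvector of $A^{-1}$ with eigenvalue $\lambda=(3-\sqrt5)/2\in(0,1)$ and with $|e|=\delta$. Put $K=T^2\times\{e\}$. The tori $\psi^k(K)=T^2\times\{\lambda^ke\}$, $k\in\Z$, are pairwise disjoint.

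Given $\tau>0$, choose $\eps<\min(\delta,\tau/2)$, and let $L\subset Y$ be the image of $K\times S_\eps$. It is an embedded Lagrangian torus. Write $t\geq0$ as $k+t'$, with $k\in\Z_{\geq0}$ and $0\leq t'<1$. At time $t$, the flow of $p_1$ takes $L$ to the image of $\psi^k(K)\times S_\eps$ translated by $t'$ in $q_1$. This set lies in $Y$, since $\lambda^k\leq1$. Hence the flows of $H$ and $p_1$ agree on $L$ for all $t\geq0$.

As in Lemma \ref{lem: suspension}, if $t\geq0$ and $\phi_H^t(L)$ meets $L$, then $t\leq2\eps<\tau$. Finally, $\phi_H^{-t}(L)$ meets $L$ if and only if $\phi_H^t(L)$ does. So $L$ is $\tau$-wandering. The last assertion of the theorem holds because $\phi_H^\tau\to\id$ in the $C^\infty$ topology as $\tau\to0$.
\end{proof}

\end{document}
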